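\documentclass[a4paper,leqno,11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}

\begin{document}

\title{A topological Tverberg theorem for all large numbers of parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using perfect matchings in hypergraphs and the Hopf trace formula, we prove that for every $d$ and every sufficiently large $r$, prime power or not, a continuous map from the simplex with $r(d+1)$ vertices to $\R^d$ identifies points of $r$ pairwise disjoint faces. Hence the topological Tverberg conjecture is true up to an additive constant which depends only on the dimension. This proves, for large $r$, an upper bound conjectured by Blagojevi\'c, Frick and Ziegler. The target may be any $d$-dimensional metric space, and in that generality the number of vertices is optimal.
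\end{abstract}

\maketitle

\section{Introduction}

This paper is about the part of the topological Tverberg conjecture which survives its counterexamples. Let $N_r(d)$ be the least $N$ such that every continuous map $\Delta^N\to\R^d$ admits $r$ pairwise disjoint faces whose images share a point. Generic affine maps show that $N_r(d)\geq (r-1)(d+1)$, and the conjecture predicted equality. Equality holds if $r$ is a prime power (\cite{BSS}, \cite{Oz}, \cite{Vol}). For all other $r$ it fails in large dimensions (\cite{MW}, \cite{BFZ}, \cite{AMSW}, \cite{AKS}). One is left with the weak form of the problem:

\smallskip
{\it If $r$ is not a prime power, how many more vertices are needed to force $r$ disjoint faces with a common image point?}
\smallskip

The proof in the prime power case rules out an equivariant map from a space of $r$-tuples of points to a representation sphere. \"Ozaydin asked whether such an obstruction reappears for other $r$ when $N$ is increased. Basu and Ghosh (\cite{BG}) showed that it never does for cyclic groups, for products of elementary Abelian groups and, when $r$ is odd, for dihedral groups. Avvakumov, Karasev and Skopenkov (\cite{AKS}) showed the same for the full symmetric group acting on the deleted product, when $d\geq2$.

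Accordingly, the known upper bounds are borrowed from prime powers. If $q\geq r$ is a prime power, then $N_r(d)\leq (r-1)(d+1)+d(q-r)$ (Theorem 5.1 of \cite{BFZ}). One can take $q-r=O(r^{0.525})$ by \cite{BHP}, but the gaps between prime powers are unbounded. Blagojevi\'c, Frick and Ziegler conjectured a formula for $N_r(d)$ (Conjecture 5.5 of \cite{BFZ}) which implies that
\begin{equation}\label{birch}
N_r(d)\leq r(d+1)-1 .
\end{equation}
This is the continuous analogue, in dimension $d$, of Birch's theorem on $3r$ points in the plane (\cite{Bir}). It is known when $r$ or $r+1$ is a prime power and when $2r+1$ is a prime (section 3 of \cite{FS}). These integers form a set of density zero. Frick and Sober\'on announced (\ref{birch}) for all $r$, but their erratum explains that the proof is incomplete (\cite{FS}).

We prove that in each dimension (\ref{birch}) holds for all but finitely many $r$. More precisely (cf.\ Theorem \ref{main}):

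\smallskip
{\it For every $d$ there is an $r_0(d)$ such that, for all $r\geq r_0(d)$, every continuous map from $\Delta^{r(d+1)-1}$ to a metric space of dimension at most $d$ admits $r$ pairwise disjoint $d$-faces whose images share a point.}
\smallskip

Thus the amount by which the topological Tverberg conjecture fails is bounded in each dimension, and is at most $d$ for large $r$ (cf.\ Corollary \ref{weak}). For metric targets the statement was proved by Karasev when $r$ is a prime power, and he observed that it is false with one vertex fewer (\cite{Kar}). So the theorem is sharp. It also gives a sharp result on connected components of fibres of maps to $\R^d$ (cf.\ Theorem \ref{conn}). We do not settle (\ref{birch}) for $r<r_0(d)$, and for $r\geq r_0(d)$ we do not decide which of the $d+1$ remaining values $N_r(d)$ takes.

The proof uses no group action. The $d$-faces whose images contain a point $y$ form a $(d+1)$-uniform hypergraph, and we look for a $y$ where it has a perfect matching. In the language of Keevash and Mycroft (\cite{KM}), perfect matchings in dense hypergraphs are obstructed by space barriers, which are linear inequalities, and by divisibility barriers. We remove the second kind by cutting each hypergraph into well connected pieces, and by replacing the target with a complex which has one sheet for each piece. If there is no perfect matching, we construct a continuous family of space barriers over this complex. The family defines a map back to the simplex, and a trace computation gives a coincidence at which the barrier is violated.

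The hypergraph arguments rely on Kahn's rounding theorem (\cite{Kahn}) and on the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi (\cite{RRS}), with the reachability and lattice ideas of \cite{LM} and \cite{Han}. The use of random vertices to avoid sparse families of faces comes from Gromov's overlap theorem and Karasev's proof of it (\cite{Gro}, \cite{Kar2}).

Section 2 collects preliminaries on hypergraphs. In section 3 we construct perfect matchings, or barriers when there are none. Section 4 contains the topological argument and the main theorem, and section 5 its applications.

\section{Preliminaries}

Throughout, $d\geq1$, $k=d+1$, and $V$ is a set of $n=kr$ elements. We write $\Delta$ for the simplex with vertex set $V$ and identify its faces with subsets of $V$. We abbreviate $\sigma\cup\{v\}$ and $\sigma\setminus\{u\}$ to $\sigma+v$ and $\sigma-u$. The indicator vector of $S\subset V$ is $\one_S$, and $w(S)=\sum_{v\in S}w(v)$ for $w\in\R^V$. The carrier of a point of a simplicial complex is the smallest simplex containing it.

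A $k$-graph $H$ is a family of $k$-subsets of $V$, called edges. Their union is $V(H)$, and $H-X$ consists of the edges disjoint from $X\subset V$. A matching is a family of disjoint edges, and it is perfect if it covers $V$.

\begin{defn}
A {\it ridge} of $H$ is a $(k-1)$-subset of an edge. Two edges are {\it adjacent} if they share a ridge. Paths, distances and components in $H$ refer to this adjacency, and connected $k$-graphs are non-empty. We call $H$ {\it $\eta$-thick} if each of its ridges lies in at least $\eta n$ edges.
\end{defn}

\begin{lemma}\label{thick}
Let $H$ be $\eta$-thick. Every vertex of $V(H)$ lies in at least $(\eta n)^{k-1}/(k-1)!$ edges. There are at most $\eta^{-k}$ components. Each has at least $(\eta n)^k/k!$ edges and diameter at most $(2k+1)\eta^{-k}$.
\end{lemma}

\begin{proof}
Order an edge and replace its vertices one after another, staying in $H$. There are at least $\eta n$ choices at each step. Leaving one vertex in place gives the first claim. Replacing all of them shows that every ball of radius $k$ has at least $(\eta n)^k/k!$ edges, so that at most $\eta^{-k}$ such balls can be disjoint. The other claims follow.
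\end{proof}

\begin{defn}
Let $C$ be a connected $k$-graph. Two vertices $u,u'$ are {\it exchangeable} if $\tau+u$ and $\tau+u'$ belong to $C$ for some ridge $\tau$. The {\it classes} $V_1,\dots,V_m$ of $C$ are the classes of the equivalence relation which this generates on $V(C)$. We write $m=m(C)$.
\end{defn}

Adjacent edges meet each class in the same number of vertices. Hence every edge of $C$ has the same number $k_i\geq1$ of vertices in $V_i$, and $m(C)\leq k$. A ridge has {\it kind $i$} if it has only $k_i-1$ vertices in $V_i$. If $C'\subset C$ is connected, then each $V_i\cap V(C')$ is a non-empty union of classes of $C'$. So $m(C')\geq m(C)$, and in case of equality each $V_i\cap V(C')$ is a single class.

We use the following form of the Frankl--R\"odl--Pippenger theorem.

\begin{theorem}[Kahn \cite{Kahn}]\label{kahn}
For all $k$ and $\varepsilon>0$ there is an $\varepsilon'>0$ with the following property. Let $\pi$ be a non-negative weighting of the edges of a $k$-graph $H$. Suppose that the edges through any vertex have total weight at most $1$, and the edges through any two distinct vertices have total weight at most $\varepsilon'$. Then $H$ has a matching with at least $(1-\varepsilon)\sum_\sigma\pi(\sigma)$ edges.
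\end{theorem}

The next lemma will produce simplicial maps to $\Delta$. Note that it does not restrict the size of the poset.

\begin{lemma}\label{sample}
There is an $\varepsilon=\varepsilon(k)>0$ such that the following holds when $n$ is large in terms of $k$. Let $Q$ be a finite poset in which every chain has at most $k+1$ elements and every element has at most $2^{k+1}$ elements below it. For $\omega\in Q$ let $R_\omega\subset V$ have at least $n/2k$ elements, and let $\BB_\omega$ be a family of at most $\varepsilon n^{k+1}$ subsets of $V$ of size $k+1$. Then there are $v_\omega\in R_\omega$ such that, for each chain $\omega_0<\dots<\omega_j$, the vertices $v_{\omega_0},\dots,v_{\omega_j}$ are distinct and can be completed by elements of $R_{\omega_0}$ to a $(k+1)$-set outside $\BB_{\omega_0}$.
\end{lemma}

\begin{proof}
Put $\theta=2^{-2^{k+1}}/4k$. Call a tuple in $V^{k+1}$ $\omega$-bad if it has a repeated entry or its entries form a member of $\BB_\omega$. For small $\varepsilon$ and large $n$, the proportion of $\omega$-bad tuples is at most $\theta^{k+2}$. Call a tuple of length $j\leq k+1$ $\omega$-good if a uniformly random completion of it is $\omega$-bad with probability at most $\theta^{k+2-j}$. The empty tuple is good, and a good tuple of length $k+1$ is not bad. By Markov's inequality, a good tuple of length at most $k$ stays good when a vertex is appended, except for at most $\theta n$ choices of that vertex.

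Choose the $v_\omega$ along a linear extension of $Q$, so that $(v_{\omega_0},\dots,v_{\omega_j})$ is $\omega_0$-good for every chain $\omega_0<\dots<\omega_j=\omega$. There are at most $2^{2^{k+1}}$ such chains, so at most $n/4k$ elements of $R_\omega$ are excluded. In the same way each of these tuples extends, by elements of $R_{\omega_0}$, to an $\omega_0$-good tuple of length $k+1$.
\end{proof}

\section{Construction of perfect matchings and barriers}

In this section we fix $0<\eta\leq1/4$ and put
$$\gamma=\frac{\eta^{k-1}}{(k-1)!},\qquad c=\frac{\eta^k}{k!},\qquad D=(2k+1)\eta^{-k},\qquad \delta=\frac{c\,\eta^{k^2+1}}{2k}.$$
All further constants depend only on $k$ and $\eta$, and $n$ is assumed large in terms of $k$ and $\eta$.

\subsection{Decomposition into blocks}

\begin{defn}\label{block}
A {\it block} is a connected $2\eta$-thick $k$-graph $C$ such that, for every $E\subset C$ with $|E|\leq\delta n^k$, some component $C'$ of $C\setminus E$ satisfies $m(C')=m(C)$ and $|C\setminus C'|<cn^k$.
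\end{defn}

\begin{lemma}\label{decomp}
Every $k$-graph $H$ contains a $k$-graph $H'$ with $|H\setminus H'|\leq3\eta n^k$ all of whose components are blocks.
\end{lemma}

\begin{proof}
To {\it clean} a $k$-graph, repeatedly pick a ridge lying in fewer than $2\eta n$ edges and delete these edges, until the result is $2\eta$-thick (possibly empty). First clean $H$. Then perform rounds for as long as some component is not a block. In a round, delete from each such component a set $E$ violating Definition \ref{block}, and clean again. Different components share no ridge, so components which are blocks are not affected.

Each $(k-1)$-set is picked at most once in the whole process. So all the cleanings together delete at most $2\eta n^k$ edges. The quantity $|C|/n^k-m(C)$ lies in $(-k,0]$, and it drops by at least $c$ from a component which is not a block to any component left of it after the round. Thus there are at most $2k/c$ rounds. By Lemma \ref{thick} the sets $E$ account for at most $(2k/c)\eta^{-k}\delta n^k\leq\eta n^k$ edges.
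\end{proof}

For a block $C$ define
$$P(u,u')=n^{1-k}\,\#\{\text{ridges }\tau:\ \tau+u\in C,\ \tau+u'\in C\}\in[0,1].$$

\begin{lemma}\label{robust}
Let $C$ be a block.\\
(a) If $|X|\leq\delta n$, then $C-X$ is connected and has diameter at most $D$.\\
(b) For any set $\TT$ of ridges of $C$, there are at least $\eta n$ vertices $u$ such that $\tau+u\in C$ for at least $\eta|\TT|$ members $\tau$ of $\TT$.\\
(c) If a class is partitioned into sets $S,S'$ of size at least $\eta n/2$, then $\sum_{u\in S,\,u'\in S'}P(u,u')\geq\delta^2n^2$.
\end{lemma}

\begin{proof}
(a) At most $\delta n^k$ edges meet $X$, so one component of $C-X$ misses fewer than $cn^k$ edges of $C$. Since $C-X$ is $\eta$-thick, Lemma \ref{thick} excludes a second component and bounds the diameter.

(b) There are at least $2\eta n|\TT|$ pairs $(\tau,u)$ with $\tau\in\TT$ and $\tau+u\in C$. The vertices occurring in fewer than $\eta|\TT|$ pairs account for at most $\eta n|\TT|$ of them, and each other vertex for at most $|\TT|$.

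(c) Suppose not. Let a ridge $\tau$ have $a_\tau$ completions to an edge in $S$ and $b_\tau$ in $S'$. For each $\tau$ delete the smaller of these two groups of edges. By the Cauchy--Schwarz inequality, the number of deleted edges is at most
$$\sum_\tau\sqrt{a_\tau b_\tau}\leq\big(n^{k-1}\cdot\delta^2n^{k+1}\big)^{1/2}=\delta n^k.$$
Afterwards no vertex of $S$ is exchangeable with a vertex of $S'$. The component $C'$ given by Definition \ref{block} has $m(C')=m(C)$, so $V(C')$ misses $S$ or $S'$. By Lemma \ref{thick},
$$|C\setminus C'|\geq\frac1k\cdot\frac{\eta n}2\cdot\frac{(2\eta n)^{k-1}}{(k-1)!}\geq cn^k,$$
which is a contradiction.
\end{proof}

\subsection{Absorbers}

For the rest of the section, $C$ is a block contained in a $k$-graph $G$. We keep the notation $V_i$ and $k_i$ for its classes and their multiplicities.

\begin{defn}
A vertex $v\in V$ {\it serves} $V_i$ if $\tau+v\in G$ for at least $\gamma n^{k-1}$ ridges $\tau$ of $C$ of kind $i$. A set $U\subset V$ of size $kt$, with $t$ an integer, is {\it balanced} if there is a map $\chi:U\to\{1,\dots,m\}$ such that each $v\in U$ serves $V_{\chi(v)}$ and $|\chi^{-1}(i)|=k_it$ for all $i$. We call $\chi$ a {\it balancing}.
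\end{defn}

A vertex may serve several classes or none. By Lemma \ref{thick} every vertex of $V_i$ serves $V_i$, so the edges of $C$ are balanced. Every balanced set is a disjoint union of balanced $k$-sets.

\begin{lemma}\label{absorb}
There is a constant $\alpha_0\in(0,\delta]$ such that, for $\alpha=\alpha_0/(2^{k+1}kD)$ and some constant $\beta>0$, the following holds. If $|X|\leq\alpha_0n$, then $C-X$ contains a matching $A$ with at most $\alpha n$ edges such that, for every balanced $U\subset V\setminus V(A)$ with $|U|\leq\beta n$, the set $V(A)\cup U$ is a disjoint union of edges of $G$.
\end{lemma}

We call such a matching $A$ an {\it absorber} for $(C,G)$.

\begin{proof}
A {\it route} of length $l\geq1$ from $u_0$ to $u_l$ is a sequence $(\tau_1,u_1,\dots,\tau_l,u_l)$ of ridges and vertices with $\tau_j+u_j\in C$ and $\tau_j+u_{j-1}\in G$ for all $j$. We claim that there are constants $L$ and $\xi>0$ such that, if $v$ serves $V_i$ and $u\in V_i$, then for some $l\leq L$ there are at least $\xi n^{kl-1}$ routes of length $l$ from $v$ to $u$.

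Put $\xi_1=\eta\gamma$ and $\xi_{j+1}=\xi_j\delta^2/2j$. Let $S_j$ be the set of $u\in V_i$ which, for some $l\leq j$, are reached from $v$ by at least $\xi_jn^{kl-1}$ routes of length $l$. These sets increase with $j$, and $|S_1|\geq\eta n$ by Lemma \ref{robust}(b). Sorting the vertices of $S_j$ by their value of $l$, we see that $u\in S_{j+1}$ whenever
\begin{equation}\label{grow}
\sum_{u'\in S_j}P(u',u)\geq\delta^2n/2 .
\end{equation}
If $|V_i\setminus S_j|\geq\eta n/2$, then by Lemma \ref{robust}(c) at least $\delta^2n/2$ vertices of $V_i\setminus S_j$ satisfy (\ref{grow}). If $|V_i\setminus S_j|<\eta n/2$, then every $u\in V_i$ satisfies (\ref{grow}), because by Lemma \ref{robust}(b) at least $\eta n$ vertices $u'\in V_i$ have $P(u',u)\geq\eta\gamma$. The claim follows with $L=\lceil2/\delta^2\rceil+2$ and $\xi=\xi_L$.

Put $g=kL$ and let $T$ be a balanced $k$-set. A {\it $T$-gadget} is a sequence in $V^{kg}$ whose consecutive $k$-tuples are disjoint edges of $C-(X\cup T)$, and whose entries together with $T$ form a disjoint union of edges of $G$. To build one, choose $\sigma\in C$ and match each $v\in T$ with its own vertex of $\sigma$ in the class $V_{\chi(v)}$. Choose a route from each $v$ to its partner, list the edges $\tau_j+u_j$ of these $k$ routes, and append further edges of $C$ until there are $g$. If all the entries are distinct and avoid $X\cup T$, this is a $T$-gadget: replace each $\tau_j+u_j$ by $\tau_j+u_{j-1}$ and add $\sigma$.

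For at least $cL^{-k}n^k$ edges $\sigma$ the claim gives the same list of $k$ lengths. So the construction yields at least $2\zeta n^{kg}$ sequences, where $2\zeta=c^{g+1}L^{-k}\xi^k$. Put $\alpha_0=\min(\delta,\zeta/8k^2g)$. At most $kg|X|n^{kg-1}+O(n^{kg-1})$ sequences have a repeated entry or meet $X\cup T$. Hence there are at least $\zeta n^{kg}$ $T$-gadgets.

Draw $t=\lfloor\alpha n/g\rfloor$ sequences from $V^{kg}$ independently and uniformly. By Chernoff's inequality, with probability $1-o(1)$ they include at least $\zeta t/2$ $T$-gadgets for every balanced $T$. The expected number of pairs of them with a common entry is at most $\binom t2(kg)^2/n\leq\zeta t/16$. So there is an outcome with the first property and with at most $\zeta t/8$ such pairs. Discard both members of each such pair, and all sequences which are not gadgets. The edges of the remaining sequences form a matching $A$, and at least $\zeta t/4$ $T$-gadgets remain for every $T$. Take $\beta=\zeta\alpha/5g$. Given $U$, split it into balanced $k$-sets and use a different gadget for each of them.
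\end{proof}

\subsection{Reserves and barriers}

In section 4 we shall have to pass continuously from one absorber to another. We do this by creating edges in $C$ and sliding them along paths of adjacent edges. The next definition describes the intermediate states.

\begin{defn}\label{reserve}
A {\it reserve} for $(C,G)$ is a vector $x=\one_{V(M)}+x_1+\dots+x_l\in[0,1]^V$, with $l\leq k$, where $M$ is a matching in $G$ containing an absorber for $(C,G)$, and each $x_j$ has one of the forms\\
(i) $\lambda\one_\sigma$, with $\sigma\in C$ and $0\leq\lambda\leq1$;\\
(ii) $\lambda\one_\sigma+(1-\lambda)\one_{\sigma'}$, with $\sigma,\sigma'$ adjacent edges of $G$ and $0\leq\lambda\leq1$.
\end{defn}

\begin{prop}\label{round}
Let $x$ be a reserve. Suppose that $\one_V=x+\sum_\sigma\pi(\sigma)\one_\sigma$, where $\sigma$ runs over the balanced edges of $G$ and $0\leq\pi(\sigma)\leq k/(\gamma n^{k-1})$. Then $G$ has a perfect matching.
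\end{prop}

\begin{proof}
Let $J$ index the terms of the form (ii), and write the two edges of such a term as $\tau_j+u_j$ and $\tau_j+u_j'$. All terms are non-negative, so $V(M)$ and the $\tau_j$ are pairwise disjoint. Let $W$ be the complement of their union. Adding the terms of the form (i) to $\pi$, we get a weighting $\pi'$ of balanced edges with
$$\one_W=\sum_{j\in J}\big(\lambda_j\one_{\{u_j\}}+(1-\lambda_j)\one_{\{u_j'\}}\big)+\sum_\sigma\pi'(\sigma)\one_\sigma .$$
Since $n=kr$, the total weight of $\pi'$ is the integer $t=r-|M|-|J|$.

Fix a balancing of each balanced edge. The identity then describes a flow in a bipartite graph. Each vertex of $W$ sends one unit, each $j\in J$ receives one unit from $\{u_j,u_j'\}$, and each class $V_i$ receives $k_it$ units from vertices which serve it. The supplies and demands are integers, so there is an integral flow with the same properties. It completes the $\tau_j$ to disjoint edges of $G$, and the set $W'$ of the other vertices of $W$ is balanced.

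The edges contained in $W'$ have total $\pi$-weight at least $t-k$, and the edges through two given vertices have $\pi$-weight at most $k/\gamma n$. By Theorem \ref{kahn} there is a matching $M'$ of balanced edges inside $W'$ such that $U=W'\setminus V(M')$ has at most $\beta n/(k^2+1)$ elements.

The set $U$ need not be balanced, so we enlarge it. Let $\chi'$ be the balancing of $V(M')$ given by the balancings of its edges. Let $\chi$ be a balancing of $W'$ which agrees with $\chi'$ at as many vertices as possible. Form a directed multigraph on $\{1,\dots,m\}$ with an arc from $\chi'(v)$ to $\chi(v)$ for each $v\in V(M')$ at which they differ. It has no directed cycle, since along a cycle we could change $\chi$ to $\chi'$. At the node $i$, the indegree exceeds the outdegree by at most $k_it-k_i|M'|=k_i|U|/k$. So the arcs split into at most $|U|$ directed paths, and there are at most $k|U|$ arcs.

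Remove from $M'$ the edges on which $\chi$ and $\chi'$ differ. The uncovered part of $W'$ is now balanced by $\chi$, and has at most $(k^2+1)|U|\leq\beta n$ elements. The absorber in $M$ completes the perfect matching.
\end{proof}

\begin{defn}
A vector $w\in\R^V$ is a {\it barrier} for $(C,G)$ if, for every $v\in V$, at most $(k+1)\eta n^{k-1}$ ridges $\tau$ of $C$ satisfy both $\tau+v\in G$ and $w(\tau+v)>0$.
\end{defn}

\begin{cor}\label{barrier}
If $G$ has no perfect matching and $x$ is a reserve for $(C,G)$, then there is a barrier $w$ for $(C,G)$ with $w\cdot(\one_V-x)>0$.
\end{cor}

\begin{proof}
Consider the pairs $(v,E)$ where $E$ is a set of at least $\gamma n^{k-1}$ balanced edges of $G$ through $v$, and the cone generated by the corresponding vectors $\sum_{\sigma\in E}\one_\sigma$. Suppose that $\one_V-x$ lies in this cone, with coefficients $\lambda_{v,E}$. The coordinate at $v$ gives $\sum_E\lambda_{v,E}\leq1/(\gamma n^{k-1})$. So each edge has total coefficient at most $k/(\gamma n^{k-1})$, contradicting Proposition \ref{round}.

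By Farkas' lemma some $w$ is positive on $\one_V-x$ and non-positive on the cone. For each $v$, fewer than $\gamma n^{k-1}$ balanced edges $\sigma$ through $v$ have $w(\sigma)>0$. If $\tau$ has kind $i$ and $\tau+v\in G$ is not balanced, then $v$ does not serve $V_i$. This happens for fewer than $k\gamma n^{k-1}$ ridges $\tau$. Since $\gamma\leq\eta$, the vector $w$ is a barrier.
\end{proof}

\section{Construction of Tverberg partitions}

Let $Y$ be a finite simplicial complex of dimension at most $d$ and $f:\Delta\to Y$ a continuous map. Up to Proposition \ref{poly} we assume, for a contradiction, that
\begin{equation}\label{hyp}
\text{no point of $Y$ lies in the images of $r$ pairwise disjoint $d$-faces.}
\end{equation}
The number $\eta$ will be chosen in the proof of that proposition, in terms of $k$ alone.

For a vertex $a$ of $Y$, let $F_a$ be the family of faces of $\Delta$ whose images meet the open star of $a$. It is closed under taking supersets. Let $H_a$ be the $k$-graph of the $k$-sets in $F_a$, and let $G_a$ be the union of the $H_{a'}$ over all $a'$ equal or adjacent to $a$. Each point of $Y$ has a neighbourhood which meets only those $f(\sigma)$ that contain the point. So after subdividing $Y$ we may assume that no $G_a$ has a perfect matching.

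Apply Lemma \ref{decomp} to each $H_a$, and let $\PP_a$ be the set of components of $H_a'$. It consists of at most $\eta^{-k}$ blocks. Let $K$ be the simplicial complex with simplices
$$\nu=\{(a_0,C_0),\dots,(a_j,C_j)\},$$
where $\{a_0,\dots,a_j\}$ is a $j$-simplex of $Y$, $C_i\in\PP_{a_i}$, and $|C_0\cap\dots\cap C_j|>\delta n^k$. We say that $\nu$ lies over $\{a_0,\dots,a_j\}$.

\subsection{A continuous family of barriers}

\begin{prop}\label{family}
There is a continuous map $K\to\R^V$, $z\mapsto w_z$, such that for every $z$:\\
(a) $w_z$ is a convex combination of at most $k$ vectors, each of which is a barrier for $(C,G_a)$ for some vertex $(a,C)$ of the carrier of $z$;\\
(b) the set $R(z)=\{u\in V:(k-1)w_z(u)+\max w_z>0\}$ has at least $n/2k$ elements.
\end{prop}

\begin{proof}
By induction on dimension we attach to each simplex $\nu$ of $K$ a set $X_\nu\subset V$ and a path $x_\nu:[0,1]\to[0,1]^V$ supported on $X_\nu$. The set $X_\nu$ will have at most $2^{-k}\alpha_0n$ elements and will be disjoint from $X=\bigcup_{\nu'\subsetneq\nu}X_{\nu'}$.

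As $|X|\leq\delta n$, the blocks of $\nu$ have a common edge $\sigma_\nu$ disjoint from $X$. For each $(a,C)\in\nu$ choose an absorber for $(C,G_a)$, so that the absorbers are vertex-disjoint from each other and from $X\cup\sigma_\nu$. List all their edges as $e_1,\dots,e_t$, where $t\leq k\alpha n$. If $e_j$ comes from the block $C$, choose a path of length at most $D$ from $\sigma_\nu$ to $e_j$ in $C-(X\cup e_1\cup\dots\cup e_{j-1})$. These choices are possible by Lemmas \ref{absorb} and \ref{robust}(a), since the sets to be avoided have at most $|X|+k+k^2\alpha n\leq\alpha_0n$ elements. Let $X_\nu$ be the union of the edges on these paths. Then $|X_\nu|\leq k+kD\alpha n\leq2^{-k}\alpha_0n$.

The path $x_\nu$ starts at $0$ and has $t$ stages. During stage $j$ it equals $\one_{e_1}+\dots+\one_{e_{j-1}}+x'$, where $x'$ first grows linearly from $0$ to $\one_{\sigma_\nu}$, and then moves linearly from edge to edge of the chosen path until it reaches $\one_{e_j}$.

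Let $\lambda_\nu(z)$ be the barycentric coordinates of $z$ in the barycentric subdivision of $K$, and define the continuous map
$$x(z)=\sum_\nu x_\nu\big(\min(1,k\lambda_\nu(z))\big).$$
The $\nu$ with $\lambda_\nu(z)>0$ form a chain of at most $k$ simplices, and their sets $X_\nu$ are disjoint. So $x(z)\in[0,1]^V$, and its coordinates add up to at most $n/2$.

Let $(a,C)$ be a vertex of the smallest simplex of this chain. For each $\nu$ in the chain, $\sigma_\nu$ lies in $C$ and all the edges used by $x_\nu$ lie in $G_a$. For at least one of them $\lambda_\nu(z)\geq1/k$, and its term contains a complete absorber for $(C,G_a)$. Hence $x(z)$ is a reserve for $(C,G_a)$. By Corollary \ref{barrier} there is a barrier $w$ for $(C,G_a)$ such that $w\cdot(\one_V-x(z'))>0$ for all $z'$ in a neighbourhood of $z$. We take this neighbourhood inside the open star of $(a,C)$.

Since $\dim K\leq d$, there is a partition of unity subordinate to these neighbourhoods with at most $k$ non-zero functions at each point. Combining the barriers by it gives a continuous family $w_z$ which satisfies (a) and $w_z\cdot b>0$, where $b=\one_V-x(z)$. In particular $\mu=\max w_z$ is positive. Outside $R=R(z)$ we have $w_z\leq-\mu/(k-1)$, so
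$$0<w_z\cdot b\leq\mu\,b(R)-\frac{\mu}{k-1}\big(b(V)-b(R)\big).$$
Thus $|R|\geq b(R)>b(V)/k\geq n/2k$.
\end{proof}

\subsection{Lifting the map on chains}

The map $f$ need not lift to $K$. We show that on chains it does lift, away from a sparse set of faces.

Given auxiliary vertices $o_1,\dots,o_{k-1}\in V$, depending on $a$, put $\hat\sigma=\sigma\cup\{o_1,\dots,o_{k-|\sigma|}\}$ for $\sigma\in F_a$ with $|\sigma|\leq k$. Define the {\it label} $\ell_a(\sigma)$ to be the block in $\PP_a$ which has $\hat\sigma$ as an edge, if there is one. In particular the label of a $k$-set is the block containing it.

\begin{defn}
Let $\Lambda$ be a simplex of $Y$. A $(k+1)$-set $S\subset V$ is {\it $\Lambda$-regular} if\\
(i) for each $a\in\Lambda$, the label $\ell_a$ is defined and constant on the proper subsets of $S$ which belong to $F_a$;\\
(ii) for each $\sigma\subsetneq S$, the set $\{(a,\ell_a(\sigma)):a\in\Lambda,\ \sigma\in F_a\}$ is empty or a simplex of $K$.
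\end{defn}

\begin{lemma}\label{regular}
The auxiliary vertices can be chosen so that, for every $\Lambda$, the number of $(k+1)$-sets which are not $\Lambda$-regular is $O_k(\eta)n^{k+1}$.
\end{lemma}

\begin{proof}
Fix $a$, and draw $o_1,\dots,o_{k-1}$ and the $k+1$ elements of $S$ independently and uniformly. The probability that two of these $2k$ vertices coincide, or that $k$ of them form an edge of $H_a\setminus H_a'$, is $O_k(\eta)$. Fix the $o_i$ so that the same bound holds for random $S$, and let $S$ avoid both events. Then $\hat\sigma\in H_a'$ for each $\sigma\subsetneq S$ in $F_a$. If $\sigma+v$ is also a proper subset of $S$, then $\hat\sigma$ and $\widehat{\sigma+v}$ share a ridge. So do any two $k$-subsets of $S$. This proves (i) for $a$.

Given (i), it suffices to check (ii) for $k$-sets $\sigma$. Such a set can fail only by lying in an intersection of blocks, taken at distinct vertices of $\Lambda$, which has at most $\delta n^k$ edges. There are at most $2^k\eta^{-k^2}\delta n^k\leq2^k\eta n^k$ such sets.
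\end{proof}

Choose a subdivision $Y'$ of $Y$ on each simplex of which the barycentric coordinates of $Y$ vary by less than $1/k$. For a vertex $b$ of $Y'$, let $\ba(b)$ be a vertex of $Y$ whose coordinate at $b$ is largest, and so at least $1/k$. For every closed simplex $\rho$ of $Y'$,
\begin{equation}\label{carrier}
\ba(\rho)\text{ is a face of the carrier in $Y$ of every point of }\rho.
\end{equation}
Let $\tilde Y$ be the simplicial complex whose simplices are the pairs $\tilde\rho=(\rho,\nu)$, where $\rho$ is a simplex of $Y'$ and $\nu$ is a simplex of $K$ over $\ba(\rho)$. The vertices of $\tilde\rho$ are the $(b,C)$ with $b\in\rho$ and $(\ba(b),C)\in\nu$. There are simplicial projections $p:\tilde Y\to Y'$ and $\kappa:\tilde Y\to K$, and $p$ is injective on each simplex.

We write $\CC_*$ for simplicial chains with coefficients in $\Z/2$, and $\langle\,\cdot\,,\rho\rangle$ for the coefficient of $\rho$. A simplicial approximation of $f$ on a subdivision of $\Delta$ induces a chain map $\phi:\CC_*(\Delta)\to\CC_*(Y')$. If $\rho$ occurs in $\phi\sigma$, then $f(\sigma)$ meets a simplex of $Y'$ containing $\rho$. So (\ref{carrier}) gives
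\begin{equation}\label{support}
\langle\phi\sigma,\rho\rangle=1\ \Longrightarrow\ \sigma\in F_a\text{ for all }a\in\ba(\rho).
\end{equation}
Define a linear map $\psi:\CC_*(\Delta)\to\CC_*(\tilde Y)$ by letting $(\rho,\nu)$ occur in $\psi\sigma$ if and only if $\rho$ occurs in $\phi\sigma$ and $\ell_a(\sigma)=C$ for all $(a,C)\in\nu$. Both $\phi$ and $\psi$ vanish in degrees above $d$.

\begin{lemma}\label{lift}
Let $\rho$ be a simplex of $Y'$, let $\Lambda$ be the carrier in $Y$ of a point of $\rho$, and let $\sigma$ be a face of a $\Lambda$-regular set $S$. Then
$$\langle p\psi\sigma,\rho\rangle=\langle\phi\sigma,\rho\rangle,\qquad\text{and}\qquad\langle\psi\partial\sigma,\tilde\rho\rangle=\langle\partial\psi\sigma,\tilde\rho\rangle\quad\text{for all }\tilde\rho=(\rho,\nu).$$
\end{lemma}

\begin{proof}
For every simplex $\rho'\supseteq\rho$ we have $\ba(\rho')\subset\Lambda$ by (\ref{carrier}). If $\rho'$ occurs in $\phi\sigma$, then by (\ref{support}) and regularity exactly one simplex over $\rho'$ occurs in $\psi\sigma$, the one given by the labels of $\sigma$. Taking $\rho'=\rho$ proves the first formula.

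Put $e=1$ if, for each $(a,C)\in\nu$, the label $\ell_a$ takes no value other than $C$ on the proper subsets of $S$. Put $e=0$ otherwise. By (i), applied to the facets of $\sigma$, we have $\langle\psi\partial\sigma,\tilde\rho\rangle=e\langle\phi\partial\sigma,\rho\rangle$. Again by (i), the simplex over $\rho'$ found above contains $\tilde\rho$ exactly when $e=1$. Hence $\langle\partial\psi\sigma,\tilde\rho\rangle=e\langle\partial\phi\sigma,\rho\rangle$. The two agree because $\phi$ is a chain map.
\end{proof}

\subsection{The trace argument}

\begin{prop}\label{poly}
If $n$ is large in terms of $k$, no map $f:\Delta\to Y$ satisfies (\ref{hyp}).
\end{prop}

\begin{proof}
We first construct maps back to $\Delta$. Let $Y''$ and $\tilde Y''$ be obtained from $Y'$ and $\tilde Y$ by the same number of barycentric subdivisions, so that $p$ stays simplicial. The condition $u\in R(z)$ is open in $z$. Hence, after enough subdivisions, the set
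$$R_\omega=\bigcap_{y\in\omega}R(\kappa(y))$$
has at least $n/2k$ elements for every closed simplex $\omega$ of $\tilde Y''$. For a simplex $\omega$ of $Y''$ put $R_\omega=V$. Let $Q$ be the disjoint union of the posets of non-empty simplices of $Y''$ and $\tilde Y''$, with the further relations $\omega<\tilde\omega$ whenever $\omega\subseteq p(\tilde\omega)$. It satisfies the hypotheses of Lemma \ref{sample}.

For $\omega\in Q$, let $\Lambda_\omega$ be the carrier in $Y$ of the barycentre of $\omega$ or of $p(\omega)$, as appropriate. Put into $\BB_\omega$ all $(k+1)$-sets which are not $\Lambda_\omega$-regular. If $\omega$ is a simplex of $\tilde Y''$ we add further sets. Let $z_\omega\in K$ be the image of its barycentre, and fix a vertex $v^*_\omega$ at which $w_{z_\omega}$ is largest. Write $w_{z_\omega}$ as a convex combination of at most $k$ barriers $w^i$ for pairs $(C_i,G_{a_i})$, as in Proposition \ref{family}(a). Add to $\BB_\omega$ every $(k+1)$-set which contains $v^*_\omega$, or contains a ridge $\tau$ of some $C_i$ with
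\begin{equation}\label{exc}
\tau+v^*_\omega\in G_{a_i}\quad\text{and}\quad w^i(\tau+v^*_\omega)>0 .
\end{equation}
By Lemma \ref{regular} and the definition of a barrier, $|\BB_\omega|\leq B\eta n^{k+1}$ for large $n$, where $B$ depends only on $k$. We take $\eta=\min(1/4,\varepsilon(k)/B)$. Then every lower bound imposed on $n$ depends only on $k$, and Lemma \ref{sample} provides vertices $v_\omega$.

These vertices define a simplicial map from the order complex of $Q$ to $\Delta$. Composing with subdivision operators, we obtain chain maps
$$s_0:\CC_*(Y')\to\CC_*(\Delta),\qquad s:\CC_*(\tilde Y)\to\CC_*(\Delta).$$
In the same way the prism operator, which sends a chain $\omega_0<\dots<\omega_j$ of simplices of $\tilde Y''$ to
$$\sum_{i=0}^j\big(p(\omega_0)<\dots<p(\omega_i)<\omega_i<\dots<\omega_j\big),$$
gives a map $h:\CC_*(\tilde Y)\to\CC_{*+1}(\Delta)$ with $\partial h+h\partial=s+s_0p$.

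Every face occurring in $s_0\rho$ or in $h\tilde\rho$ comes from a chain whose smallest element $\omega_0$ lies in $\rho$ or in $\tilde\rho$. It is therefore a face of a $\Lambda_{\omega_0}$-regular set, and Lemma \ref{lift} applies to it. Let $\tr$ denote the trace modulo $2$, summed over all degrees. The second formula of that lemma gives
$$\tr(\psi\partial h)=\tr(\partial\psi h)=\tr(\psi h\partial),$$
so that $\tr(\psi s)=\tr(\psi s_0p)$. Using the first formula, we get
$$\tr(\psi s)=\tr(p\psi s_0)=\tr(\phi s_0)=\tr(s_0\phi)=1.$$
The last equality is the Hopf trace formula, since $s_0\phi$ is an augmentation preserving chain map from $\CC_*(\Delta)$ to itself.

It follows that there are a simplex $\tilde\rho=(\rho,\nu)$ and a chain $\omega_0<\dots<\omega_j$ of simplices of $\tilde Y''$ inside $\tilde\rho$ such that $\sigma=\{v_{\omega_0},\dots,v_{\omega_j}\}$ satisfies $\langle\psi\sigma,\tilde\rho\rangle=1$. Let $z$, $v^*$, $w^i$ and $(a_i,C_i)$ be the data attached to $\omega_0$. As $z\in\nu$, each $(a_i,C_i)$ is a vertex of $\nu$. Every simplex of the chain contains the barycentre of $\omega_0$, so all the sets $R_{\omega_0},\dots,R_{\omega_j}$ lie in $R(z)$. By Lemma \ref{sample}, $\sigma$ is contained in a $(k+1)$-set $S\subset R(z)$ outside $\BB_{\omega_0}$. In particular $v^*\notin S$.

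Choose a $k$-set $\sigma^+$ with $\sigma\subseteq\sigma^+\subset S$. For each $(a,C)\in\nu$, regularity gives $\ell_a(\sigma^+)=\ell_a(\sigma)=C$, that is, $\sigma^+\in C$. We claim that for some $u\in\sigma^+$,
$$\sigma^+-u+v^*\in F_a\quad\text{for all }a\in\ba(\rho).$$
If $\sigma\neq\sigma^+$, any $u\in\sigma^+\setminus\sigma$ works by (\ref{support}). If $\sigma=\sigma^+$, then $\sigma+v^*$ has dimension $d+1$, so $\phi\partial(\sigma+v^*)=\partial\phi(\sigma+v^*)=0$. Since $\rho$ occurs in $\phi\sigma$, it occurs in $\phi(\sigma-u+v^*)$ for some $u\in\sigma$, and (\ref{support}) proves the claim.

Put $\tau=\sigma^+-u$. For each $i$ it is a ridge of $C_i$ with $\tau+v^*\in G_{a_i}$. As $S\notin\BB_{\omega_0}$, condition (\ref{exc}) fails, so $w^i(\tau+v^*)\leq0$. Hence $w_z(\tau+v^*)\leq0$. On the other hand $\tau\subset R(z)$, so each of the $k-1$ vertices of $\tau$ has weight greater than $-w_z(v^*)/(k-1)$. This gives $w_z(\tau+v^*)>0$, a contradiction.
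\end{proof}

The main theorem follows by passing to nerves.

\begin{theorem}\label{main}
For every $d\geq1$ there is an $r_0(d)$ such that the following holds for every integer $r\geq r_0(d)$. Let $Z$ be a metric space of covering dimension at most $d$, and let $f:\Delta^{r(d+1)-1}\to Z$ be continuous. Then there are pairwise disjoint $d$-faces $\sigma_1,\dots,\sigma_r$ with $f(\sigma_1)\cap\dots\cap f(\sigma_r)\neq\varnothing$.
\end{theorem}

\begin{proof}
Replacing $Z$ by the image of $f$, we may assume that it is compact. Suppose the conclusion fails. Then every point of $Z$ has a neighbourhood which does not meet the images of $r$ pairwise disjoint $d$-faces. Refine these neighbourhoods to a finite open cover whose nerve $Y$ has dimension at most $d$. A partition of unity gives a map $Z\to Y$, each fibre of which lies in a member of the cover. The composite $\Delta\to Y$ satisfies (\ref{hyp}), contradicting Proposition \ref{poly}.
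\end{proof}

\section{Applications}

We begin with the weak form of the topological Tverberg conjecture.

\begin{cor}\label{weak}
If $r\geq r_0(d)$, then
$$(r-1)(d+1)\leq N_r(d)\leq(r-1)(d+1)+d .$$
Consequently, for every $d$ there is a constant $c_d$ such that $N_r(d)\leq(r-1)(d+1)+c_d$ for all $r\geq2$.
\end{cor}

\begin{proof}
The upper bound is Theorem \ref{main} for $Z=\R^d$. For smaller $r$, use that $N_r(d)\leq N_{r_0(d)}(d)$.
\end{proof}

The number of vertices in Theorem \ref{main} cannot be reduced. The following example is Theorem 5.1 of \cite{Kar}.

\begin{exam}\label{cone}
Take the simplex with $r(d+1)-1$ vertices, and let $Z$ be the cone over its $(d-1)$-skeleton. Map the barycentric subdivision simplicially to $Z$, fixing the barycentres of the faces of dimension less than $d$ and sending the other barycentres to the apex. Among $r$ pairwise disjoint faces, one has dimension less than $d$. Its image lies in the base of the cone and misses the images of the others.
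\end{exam}

For maps to $\R^d$, the same number of vertices is exact if the $r$ points are required to lie in one component of a fibre.

\begin{theorem}\label{conn}
Let $r\geq r_0(d)$. Every continuous map $\Delta^N\to\R^d$ has a fibre with a connected component meeting $r$ pairwise disjoint faces if and only if $N\geq r(d+1)-1$.
\end{theorem}

\begin{proof}
Collapsing the components of the fibres factors the map as $\Delta^N\to Z\to\R^d$, where $Z$ is compact and metrizable and the second map has zero-dimensional fibres. This is the monotone-light factorization (\cite{Why}). A map of compact metric spaces with zero-dimensional fibres cannot lower dimension (Theorem VI 7 of \cite{HW}), so $\dim Z\leq d$. If $N\geq r(d+1)-1$, we apply Theorem \ref{main} to the restriction of $\Delta^N\to Z$ to a face of that dimension.

For smaller $N$, compose the map of Example \ref{cone} with a generic simplexwise linear map from the cone to $\R^d$, and restrict to a face if necessary. The second map has finite fibres. So each component of a fibre of the composite lies in a fibre of the first map.
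\end{proof}

Finally we obtain a version of Birch's theorem in spaces without a linear structure.

\begin{cor}
Let $r\geq r_0(d)$, and let $Z$ be a $\mathrm{CAT}(0)$ space of covering dimension at most $d$. Any $r(d+1)$ points of $Z$ can be divided into $r$ sets of $d+1$ points whose convex hulls have a common point.
\end{cor}

\begin{proof}
Non-empty convex subsets of $Z$ are contractible. By induction over skeleta, there is a map $\Delta\to Z$ which sends the vertices to the given points and each face into the convex hull of the images of its vertices. Now apply Theorem \ref{main}.
\end{proof}

\end{document}
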